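\documentclass[draftcls,onecolumn,12pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[4]
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathsf{T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\TC}{TC}

\begin{document}
\title{Uncomputability of Capacity for Degraded Multicast Cognitive and Compound Gaussian Broadcast Channels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The \emph{Multicast Cognitive Interference Channel} (CIFC) is studied when each of its $N$ primary receivers is a degraded version of each of its $M$ secondary receivers. All pairs of receivers are then in very weak interference, and with a silent primary transmitter the model is the \emph{degraded compound Broadcast Channel}. Superposition coding is known to be optimal if one group has a single receiver, or if a fictitious receiver can be placed between the two groups. We show that the general problem has no solution of this kind. For $N=M=3$, no algorithm approximates the capacity region to within any fixed number of bits. This holds for finite alphabets, and it holds for the multi-antenna Gaussian broadcast channel with rational noise covariances and a total power constraint. The converse applies to arbitrary codes and rests on a low-SNR expansion of mutual information that is uniform in the block length. We also find the group sizes for which superposition coding is optimal on every discrete channel of this class: they are exactly those with $N\le2$ or $M=1$.
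\end{abstract}

\section{Introduction}
In the Cognitive Interference Channel (CIFC) of Devroye \textit{et al.}~\cite{Devroye}, two transmitters serve two receivers, and the secondary transmitter knows both messages. The regime that concerns us is \emph{very weak interference}, where the secondary receiver is the better of the two. Superposition coding is optimal there~\cite{Wu,Jovicic}, as it is for the degraded Broadcast Channel (BC).

Benammar, Piantanida and Shamai~\cite{BPS} replaced the two receivers by a group of $N$ primary receivers and a group of $M$ secondary receivers. They proved that superposition coding remains optimal in very weak interference when $N=1$ or $M=1$, and proposed arbitrary group sizes as the next problem.

When the primary transmitter is silent, this problem concerns the compound BC. Weingarten \textit{et al.}~\cite{WLSSV} found the capacity region of the discrete and of the multi-antenna Gaussian compound BC under one assumption: some fictitious receiver is degraded with respect to every strong receiver, and every weak receiver is degraded with respect to it. The more natural assumption is that each weak receiver is degraded with respect to each strong one. Chong and Liang~\cite{ChongLiang} showed that this suffices in special cases involving two realizations of a user or two transmit antennas. To our knowledge the general case has remained open. It is a basic test of the theory, since every BC in such a compound family is degraded, with the same decoding order.

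Negative results are known for channels without such an order. Marton's inner bound is not tight for the general BC~\cite{HLL}. Wydaeghe~\cite{Wydaeghe} proved that the capacities of Gaussian relay and interference networks with many nodes are uncomputable, and surveys related results for discrete channels. His proof applies the theorem $\mathsf{MIP}^*=\mathsf{RE}$~\cite{MIP} to subspaces of a block of channel uses, and it relies on interference between separate senders. We use the same source of undecidability, and we too let the block length play the role of matrix dimension. Our channels have one sender and six receivers ordered by degradedness, which calls for a different construction and a different converse.

\subsection*{Contributions and outline:}
Section~\ref{sec:def} defines the model and recalls the superposition inner bound. Section~\ref{sec:gauss} treats the Gaussian channel and contains the main result:
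\begin{itemize}
\item The capacity region of the pairwise degraded multi-antenna Gaussian compound BC, with three receivers in each group, cannot be approximated by any algorithm (Theorem~\ref{thm:main}).
\end{itemize}
Section~\ref{sec:dm} treats the discrete memoryless Multicast CIFC and gives the following results:
\begin{itemize}
\item Superposition coding is optimal for all pairwise degraded channels if and only if $N\le2$ or $M=1$ (Theorem~\ref{thm:threshold}).
\item The capacity region is uncomputable as soon as $N,M\ge3$ (Theorem~\ref{thm:dm}).
\end{itemize}
Section~\ref{sec:disc} discusses the scope of these statements. The longer proofs are in the appendices.

\subsection*{Notations and conventions}
Logarithms are natural unless stated otherwise. We write $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_F$ for the Euclidean, operator and Frobenius norms, and $\preceq$ for the positive semidefinite order. When $n$ channel uses are considered, a matrix $A$ of fixed size also stands for $A\otimes I_n$. Indices in $[1:3]$ are taken modulo $3$. The letter $G$ denotes a standard Gaussian vector independent of the input. A real quantity is \emph{approximable from above} if some algorithm, given the data that define it, lists rational numbers whose infimum is that quantity.

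\section{Problem Definition and Inner Bound}\label{sec:def}
The channel is memoryless, with inputs $(X_1,X_2)$ and outputs $Y_j$, $j\in[1:N]$, and $Z_k$, $k\in[1:M]$. The messages $W_1,W_2$ are independent and uniform. The encoders send $X_1^n(W_1)$ and $X_2^n(W_1,W_2)$. Every $Y_j$ must decode $W_1$ and every $Z_k$ must decode $W_2$, with vanishing average error probability. The capacity region $\mathcal C$ is the closure of the set of achievable pairs $(R_1,R_2)$. For $\mu>0$ we set
\[
C(\mu)\equiv\max_{(R_1,R_2)\in\mathcal C}\ (\mu R_1+R_2).
\]

\begin{assumption}[Pairwise degradedness]\label{ass}
For all $j$ and $k$, the channel to $Y_j$ is a stochastically degraded version of the channel to $Z_k$.
\end{assumption}

Assumption~\ref{ass} implies the very weak interference conditions of~\cite{BPS}, namely $I(U;Y_j|X_1)\le I(U;Z_k|X_1)$ and $I(UX_1;Y_j)\le I(UX_1;Z_k)$, for all $j,k$. When $X_1$ is constant we write $X=X_2$ and speak of the compound BC.

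Let $\cR$ be the set of rate pairs such that, for some $P_{UX_1X_2}$,
\begin{equation}\label{eq:sup}
R_1\le\min_j I(UX_1;Y_j),\qquad R_2\le\min_k I(X_2;Z_k|UX_1).
\end{equation}
For finite alphabets the support lemma bounds the alphabet of $U$, so $\cR$ is closed.

\begin{lemma}[Inner bound]\label{lem:inner}
Under Assumption~\ref{ass}, $\cR\subseteq\mathcal C$. For the compound BC,
\begin{equation}\label{eq:multi}
C(\mu)=\sup_{n}\ \sup_{P_{UX^n}}\ \frac1n\Bigl[\mu\min_j I(U;Y_j^n)+\min_k I(X^n;Z_k^n|U)\Bigr].
\end{equation}
For a Gaussian channel with average power constraint $P$, the same holds with $\E|X^n|^2\le nP$. The supremum is unchanged if $(U,X^n)$ is required to have finite support.
\end{lemma}
\begin{IEEEproof}
Use superposition coding with cloud centers $(U,X_1)$. Each $Z_k$ can simulate $Y_1$, so it decodes the cloud center and then $W_2$. Applying this to blocks of $n$ letters gives one direction of~\eqref{eq:multi}. The other follows from Fano's inequality with $U=W_1$.
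\end{IEEEproof}

\section{Capacity Results for the Gaussian Compound BC}\label{sec:gauss}
The input is $X\in\R^d$, with average power at most $P$, and
\begin{equation}\label{eq:gauss}
Y_j=A_j^{1/2}X+G,\qquad Z_k=B_k^{1/2}X+G,\qquad 0\preceq A_j\preceq B_k\quad\forall j,k.
\end{equation}
The last condition gives Assumption~\ref{ass}. For positive definite matrices, \eqref{eq:gauss} is equivalent to the aligned model of~\cite{WLSSV}, in which the receivers observe $X$ in additive noises of covariances $A_j^{-1}$ and $B_k^{-1}$.

\begin{theorem}[Uncomputability]\label{thm:main}
Let $N=M=3$. Consider the channels~\eqref{eq:gauss} with arbitrary $d$, rational positive definite matrices $A_j,B_k$, and rational $P$.
\begin{enumerate}
\item The quantity $C(\mu)$, for rational $\mu$, is not approximable from above.
\item Let $f$ be a computable function with $f(d)/d\to0$, for instance a constant. No algorithm returns, for every such channel, a polygon within Hausdorff distance $f(d)$ of its capacity region.
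\end{enumerate}
\end{theorem}

The proof starts from an uncomputable matrix problem, builds a channel from it, and recovers the value of the problem from the capacity of that channel.

\subsection{A matrix problem}
An \emph{instance} consists of positive integers $r_1,\dots,r_s$ with sum $m$, and two rational $m\times m$ matrices with $0\prec Q_1,Q_2\preceq I/2$. Let $\cD_n$ be the space of matrices $\Xi=\bigoplus_{g=1}^s I_{r_g}\otimes\Xi_g$ with $\Xi_g\in\R^{n\times n}$. The \emph{value} of the instance is
\begin{equation}\label{eq:w}
w\equiv\sup\left\{\frac{\|\Xi\|_F^2}{n}\ :\ n\ge1,\ \ \Xi\in\cD_n,\ \ \begin{pmatrix}Q_1&\Xi\\ \Xi^\T&Q_2\end{pmatrix}\succeq0\right\}.
\end{equation}

\begin{lemma}\label{lem:hard}
The value $w$ is not approximable from above.
\end{lemma}
\begin{IEEEproof}
This is deduced from $\mathsf{MIP}^*=\mathsf{RE}$ in Appendix~\ref{app:hard}.
\end{IEEEproof}

\subsection{Construction of the channel}\label{sec:con}
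Let $\Pi$ be the $3\times3$ cyclic shift, and let $e_l$, $l\in[1:3]$, be the projection of $\R^3\otimes\R^m$ onto its $l$-th block.

\begin{lemma}\label{lem:O}
From $r_1,\dots,r_s$ one can compute a rational orthogonal $3m\times3m$ matrix $O$ such that:
\begin{enumerate}
\item $O$ commutes with $\Pi\otimes I_m$;
\item each of its nine $m\times m$ blocks has squared operator norm at most $0.46$;
\item the matrices that commute with all $e_l$ and all $O^\T e_jO$ are exactly the matrices $I_3\otimes\Xi$ with $\Xi\in\cD_1$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{app:O}.
\end{IEEEproof}

Let $d=6m$, and split $\R^d$ into six blocks of size $m$, labelled $1,2,3,1',2',3'$. Define
\[
Q\equiv\diag(I_3\otimes Q_1,\ I_3\otimes Q_2),\qquad a_j\equiv I_2\otimes(O^\T e_jO).
\]
The $a_j$ are orthogonal projections of rank $d/3$ that sum to $I$. Choose rationals $\eps\in(0,1/100]$ and $\eta\in(0,1/50]$, and put $\beta=(1-\eta)/2$. Let $\Lambda_j\equiv\eps a_j$, and let $\Gamma_k$ be the diagonal matrix equal to
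\[
\begin{cases}
1&\text{on blocks $k$ and $(k+1)'$},\\
\eps\beta&\text{on blocks $k+1$ and $k'$},\\
10\eps&\text{on blocks $k+2$ and $(k+2)'$}.
\end{cases}
\]
The channel and the weight are
\begin{equation}\label{eq:channel}
A_j\equiv(I-\Lambda_jQ)^{-1}\Lambda_j,\quad B_k\equiv(I-\Gamma_kQ)^{-1}\Gamma_k,\quad P\equiv\tr Q+d,\quad \mu\equiv\frac1\eps+\beta+10.
\end{equation}
All these data are rational, and $\sum_k\Gamma_k=\mu\sum_j\Lambda_j$.

We check degradedness. The relation $\Lambda_j\preceq\Gamma_k$ is equivalent to $\eps a_j\Gamma_k^{-1}a_j\preceq I$. It holds by part 2 of Lemma~\ref{lem:O}, since $0.46\,(\eps+1/\beta+1/10)<1$. For $0\prec\Lambda\preceq I$ we have $(I-\Lambda Q)^{-1}\Lambda=(\Lambda^{-1}-Q)^{-1}$. This matrix is increasing in $\Lambda$ and lies between $\Lambda$ and $2\Lambda$. By continuity the same is true for singular $\Lambda$. Hence
\[
\eps a_j\preceq A_j\preceq B_k\preceq2I\qquad\forall j,k.
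\]

The shift $I_2\otimes\Pi\otimes I_m$ fixes $Q$ and permutes the $\Lambda_j$ and the $\Gamma_k$ cyclically. Therefore
\[
b_Y\equiv-\tfrac12\log\det(I-\Lambda_jQ),\qquad b_Z\equiv-\tfrac12\log\det(I-\Gamma_kQ)
\]
do not depend on $j$ or $k$. For a covariance matrix $K=Q+\Delta$ on $n$ channel uses, \eqref{eq:channel} gives
\begin{equation}\label{eq:logdet}
\begin{aligned}
\tfrac12\log\det(I+A_jK)&=nb_Y+\tfrac12\log\det(I+\Lambda_j\Delta),\\
\tfrac12\log\det(I+B_kK)&=nb_Z+\tfrac12\log\det(I+\Gamma_k\Delta).
\end{aligned}
\end{equation}
Finally, define the computable number $C_0\equiv b_Z+\frac{\mu d}{6}\log(1+\eps)$ and the function
\[
F(\Delta)\equiv\sum_k\log\det(I+\Gamma_k\Delta)-\mu\sum_j\log\det(I+\Lambda_j\Delta).
\]

The idea is to correlate the satellite codeword in block $l$ with that in block $l'$, across time. This reduces the interference at the weak receivers and also reduces the rate of the strong ones. For correlations of the shape prescribed by $\cD_n$, the gain exceeds the loss by a fraction $\eta$. Correlations far from that shape are unprofitable.

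\subsection{Capacity of the constructed channel}
\begin{theorem}\label{thm:cap}
For every instance, the channel~\eqref{eq:channel} satisfies
\begin{equation}\label{eq:lower}
C(\mu)\ge C_0+\tfrac12\,\eps(\eta-201\eps)\,w\qquad\text{whenever }\eta>201\eps,
\end{equation}
and
\begin{equation}\label{eq:upper}
\limsup_{\eta\to0}\ \limsup_{\eps\to0}\ \frac{2\,(C(\mu)-C_0)}{\eps\eta}\le w .
\end{equation}
\end{theorem}
\begin{IEEEproof}
For achievability, take $\Xi$ feasible in~\eqref{eq:w} and let
\begin{equation}\label{eq:Delta}
\Delta(\Xi)\equiv\begin{pmatrix}0&I_3\otimes\Xi\\ I_3\otimes\Xi^\T&0\end{pmatrix}.
\end{equation}
Write $\Delta=\Delta(\Xi)$. Then $Q+\Delta\succeq0$, and conjugation by $\diag(I,-I)$ gives $Q-\Delta\succeq0$. Thus the singular values $\sigma_i$ of $\Xi$ are at most $1/2$.

Let $X^n=U+V$ with independent $U\sim\mathcal N(0,I-\Delta)$ and $V\sim\mathcal N(0,Q+\Delta)$. This input has power $P$. By~\eqref{eq:logdet},
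\begin{align*}
I(U;Y_j^n)&=\tfrac{nd}{6}\log(1+\eps)-\tfrac12\log\det(I+\Lambda_j\Delta),\\
I(X^n;Z_k^n|U)&=nb_Z+\tfrac12\log\det(I+\Gamma_k\Delta).
\end{align*}
The cyclic shift fixes $\Delta$, so these values do not depend on $j$ or $k$. Lemma~\ref{lem:inner} gives $C(\mu)\ge C_0+F(\Delta)/(6n)$.

By Lemma~\ref{lem:O}, $\Delta$ commutes with each $a_j$, so $\prod_j\det(I+\Lambda_j\Delta)=\det(I+\eps\Delta)$. Also, $I+\Gamma_k\Delta$ splits over the three pairs of blocks $(l,l')$. Therefore
\begin{align*}
F(\Delta)&=3\sum_i\Bigl[2\log(1-\eps\beta\sigma_i^2)+\log(1-100\eps^2\sigma_i^2)-\mu\log(1-\eps^2\sigma_i^2)\Bigr]\\
&\ge3\eps(\eta-201\eps)\|\Xi\|_F^2 ,
\end{align*}
where we used $\mu\ge1/\eps$ and $-x-x^2\le\log(1-x)\le-x$ on $[0,1/2]$. This proves~\eqref{eq:lower}.

The converse~\eqref{eq:upper} is given in Appendix~\ref{app:conv}. It needs a lower bound on $I(X^n;Y_j^n)$ that is exact to second order in $\eps$, uniformly in $n$. Such a bound fails for general inputs, since a low-rate codebook can be decoded at low SNR. We show that an optimal input satisfies a strong data processing inequality, and then apply Lemma~\ref{lem:snr} below.
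\end{IEEEproof}

\begin{lemma}[Dimension-free low-SNR expansion]\label{lem:snr}
Let $S\in\R^\nu$ have a finitely supported law $\pi$ with covariance $K$. Let $Y=\sqrt\eps S+G$, with $0<\eps\le1/100$. Suppose that
\begin{equation}\label{eq:sdpi}
D(\pi'_Y\|\pi_Y)\le3\eps\,D(\pi'\|\pi)\qquad\text{for all }\pi'\ll\pi,
\end{equation}
where $\pi'_Y$ is the output law for the input law $\pi'$. Then $K\preceq4I$ and
\[
I(S;Y)\ge\tfrac12\log\det(I+\eps K)-50\,\eps^{9/4}\nu .
\]
\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{app:snr}.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:cap} shows that
\begin{equation}\label{eq:inf}
w=\inf\ \frac{2\,(C(\mu)-C_0)}{\eps(\eta-201\eps)},
\end{equation}
where the infimum is over the admissible rationals $\eps,\eta$ with $\eta>201\eps$. The matrices $A_j$ in~\eqref{eq:channel} are singular, so add $\xi I$ to every $A_j$ and $B_k$. This preserves degradedness and amounts to giving each receiver an extra observation $\sqrt\xi X+G$. By~\eqref{eq:multi}, it increases $C(\mu)$ by an amount between $0$ and $(1+\mu)\xi P/2$. If part 1 were false, \eqref{eq:inf} would thus make $w$ approximable from above, contrary to Lemma~\ref{lem:hard}.

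For part 2, take $r$ parallel copies of a channel, with power $rP$. The result is of the form~\eqref{eq:gauss}, still with $N=M=3$, and its capacity region is $r\mathcal C$. An algorithm as in part 2 would give $C(\mu)$ to within $(1+\mu)f(rd)/r$ for every $r$. This contradicts part 1.
\end{IEEEproof}

\section{Capacity Results for the Discrete Memoryless Multicast CIFC}\label{sec:dm}
\subsection{Group sizes for which superposition coding is optimal}
\begin{theorem}\label{thm:threshold}
The equality $\mathcal C=\cR$ holds for every discrete memoryless Multicast CIFC satisfying Assumption~\ref{ass} if and only if $N\le2$ or $M=1$.
\end{theorem}
\begin{IEEEproof}
The cases $M=1$ and $N=1$ are the very weak interference theorems of~\cite{BPS}. The converse for $N=2$ is in Appendix~\ref{app:two}. For constant $X_1$, that case should be credited to Chong and Liang~\cite{ChongLiang}.

For necessity it suffices to treat $(N,M)=(3,2)$, since receivers can be duplicated. Let $X_1$ be constant and $X=(S,V_0,V)\in\{0,1\}\times\mathbb F_5\times\mathbb F_5^2$. With $V=(v_1,v_2)$, put
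\[
\ell_1=v_1,\qquad\ell_2=v_2,\qquad\ell_3=v_1+v_2,\qquad\ell_4=v_1+(2+S)v_2 .
\]
Every receiver observes $S$. In addition:
\begin{itemize}
\item $Y_j$, for $j\in[1:3]$, observes $\ell_j$ with probability $1/4$ and an erasure otherwise;
\item $Z_1$ observes $V$ with probability $1/4$ and, independently, $V_0$ with probability $31/64$, with erasures otherwise;
\item $Z_2$ observes $(J,\ell_J)$, where $J$ is uniform on $[1:4]$.
\end{itemize}
Each $Z_k$ can simulate each $Y_j$. Appendix~\ref{app:ex} shows that the pair $(\log_52+1/64,\ 61/64)$, in base-$5$ units, is achievable but lies outside $\cR$.
\end{IEEEproof}

\subsection{Uncomputability with three receivers in each group}
\begin{theorem}\label{thm:dm}
Fix $N,M\ge3$. For finite-alphabet channels with rational transition probabilities that satisfy Assumption~\ref{ass}, $C(\mu)$ is not approximable from above, and no algorithm approximates $\mathcal C$ to within a fixed Hausdorff distance. This holds even if $X_1$ is constant and there is no cost constraint.
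\end{theorem}
\begin{IEEEproof}
We quantize the channel~\eqref{eq:channel} with an error that does not depend on the block length. The details are in Appendix~\ref{app:dm}.
\end{IEEEproof}

\section{Comments and Discussion}\label{sec:disc}
\subsection{Scope of the results}
A capacity formula that optimizes entropies over alphabets of computable size, or log-determinants over a compact set of covariance matrices, can be evaluated by a grid search. Theorems~\ref{thm:main} and~\ref{thm:dm} rule out all such formulas. In particular, for every $n$ there is a discrete pairwise degraded compound BC on which $n$-letter superposition coding is strictly suboptimal. Formulas with unbounded auxiliary alphabets, such as~\eqref{eq:multi}, are not excluded.

The condition $f(d)/d\to0$ in Theorem~\ref{thm:main} cannot be dropped. Replacing each $A_j$ by $A_j/3$ lowers $I(U;Y_j^n)$ by at most $\frac{nd}{2}\log3$. The new channel has the fictitious receiver $(A_1+A_2+A_3)/3$, so its capacity region is the log-determinant region of~\cite{WLSSV}. An error linear in $d$ is therefore attainable.

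\subsection{Future line of work}
Our theorems concern a single algorithm for all channels. They do not exhibit one channel whose capacity is an uncomputable number. The number of antennas is unbounded, so the scalar Gaussian models of~\cite{BPS} are not covered. For discrete channels with $M=2$ and $N\ge3$, superposition coding fails, but we have not decided whether the capacity region is computable.

\appendices

\section{Proof of Lemma~\ref{lem:hard}}\label{app:hard}
We use the theorem of Ji \textit{et al.}~\cite{MIP} in the following real form, which is derived in~\cite[Sec.~4]{Wydaeghe}. From a Turing machine one can compute finite sets of questions $x$ and answers $a$, and a set of \emph{forbidden} quadruples $(x,a,y,b)$, with the properties below. A \emph{strategy} is a family of real $n\times n$ orthogonal projections $E^x_a$, for any $n$, with $\sum_aE^x_a=I$ for each $x$.
\begin{enumerate}
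\item[(i)] If the machine halts, some strategy has $E^x_aE^y_b=0$ for all forbidden quadruples.
\item[(ii)] Otherwise every strategy has $\frac1n\sum_{\rm forbidden}\tr(E^x_aE^y_b)\ge1/2$.
\end{enumerate}
Here the question sets of the two players are made disjoint, and the forbidden quadruples are the losing ones of positive probability.

\underline{\textit{A linear space of matrices:}}
Take variables $V_0$ and $V^x_a$ subject to $\sum_aV^x_a=V_0$ for each $x$. Form a block-diagonal matrix $V$ with one block $V_0$, and one block
\[
\frac15\begin{pmatrix}3V_0&4S\\4S&-3V_0\end{pmatrix},\qquad S=V_0-2V',
\]
for each $V'$ of the form $V^x_a$, or $V^x_a+V^y_b$ with $(x,a,y,b)$ forbidden. With scalar variables, $V$ ranges over a rational subspace $\mathcal E\subseteq\R^{p\times p}$. With $n\times n$ variables, it ranges over $\mathcal E\otimes\R^{n\times n}$. Define
\[
v\equiv\sup\bigl\{\|V\|_F^2/(pn)\ :\ n\ge1,\ V\in\mathcal E\otimes\R^{n\times n},\ \|V\|\le1\bigr\}\le1 .
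\]
We claim that $v=1$ if and only if the machine halts. If it halts, the choice $V_0=I$, $V^x_a=E^x_a$ makes $V$ orthogonal.

Conversely, suppose $v=1$ and take a maximizing sequence. Write $\approx$ when the Frobenius norm of a difference, divided by $\sqrt n$, tends to zero along it. All variables are bounded in operator norm, and $V^\T V\approx I$. Reading off the blocks gives
\[
V_0^\T V_0\approx I\approx V_0V_0^\T,\qquad S^\T S\approx I,\qquad V_0^\T S\approx S^\T V_0 .
\]
Hence $T=V_0^\T V'$ satisfies $T\approx T^\T\approx T^2$ for each $V'$ above. Put $T^x_a=V_0^\T V^x_a$, so that $\sum_aT^x_a\approx I$. Expand the square of $T^x_a+T^y_b$ and that of $\sum_aT^x_a$, and take traces. This gives
\[
\tr(T^x_aT^y_b)=o(n)\ \text{ for forbidden quadruples},\qquad\sum_{a\ne a'}\tr(T^x_aT^x_{a'})=o(n).
\]
Since $\tr(T^x_aT^x_{a'})=\|T^x_aT^x_{a'}\|_F^2+o(n)$, we get $T^x_aT^x_{a'}\approx0$ for $a\neq a'$.

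Label the answers by consecutive integers. The symmetric part $T^x$ of $\sum_aa\,T^x_a$ then satisfies $h(T^x)\approx\sum_ah(a)T^x_a$ for every fixed polynomial $h$. Taking $h(t)=\prod_a(t-a)$ shows that rounding the eigenvalues of $T^x$ to the nearest label changes it by $\approx0$. Taking Lagrange polynomials shows that the spectral projections $E^x_a$ of the rounded matrix satisfy $E^x_a\approx T^x_a$. These strategies violate (ii), so the machine halts. The claim follows, and so $v$ is not approximable from above.

\underline{\textit{Reduction to an instance:}}
Choose a basis $H_1,\dots,H_s$ of $\mathcal E$ made of pairwise orthogonal integer matrices, and let $r_g=p\|H_g\|_F^2\ge p$. Define $p\times m$ matrices
\[
L=[\,H_1\ 0\,|\,\cdots\,|\,H_s\ 0\,],\qquad R^\T=[\,I_p\ 0\,|\,\cdots\,|\,I_p\ 0\,],
\]
whose $g$-th groups have $r_g$ columns. For $\Xi\in\cD_n$, the matrix $V=L\Xi R=\sum_gH_g\otimes\Xi_g$ is a general element of $\mathcal E\otimes\R^{n\times n}$, and $\|\Xi\|_F^2=p\|V\|_F^2$. Moreover
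\[
\Xi_g=\|H_g\|_F^{-2}\sum_{i,i'}(H_g)_{ii'}V_{ii'},
\]
where the $V_{ii'}$ are the $n\times n$ blocks of $V$. As $H_g$ has integer entries, this gives $\|\Xi\|\le\|V\|$.

For rational $\delta>0$ let
\[
Q_1=\tfrac{\delta^2}{2}(L^\T L+\delta^2I)^{-1},\qquad Q_2=\tfrac{\delta^2}{2}(RR^\T+\delta^2I)^{-1},
\]
and let $w_\delta$ be the value of this instance. The constraint in~\eqref{eq:w} reads $\|Q_1^{-1/2}\Xi Q_2^{-1/2}\|\le1$, that is,
\[
\left\|\begin{pmatrix}L\\ \delta I\end{pmatrix}\Xi\begin{pmatrix}R&\delta I\end{pmatrix}\right\|\le\frac{\delta^2}{2}.
\]
The left side lies between $\|V\|$ and $\theta_\delta\|V\|$, where $\theta_\delta=1+c\delta+\delta^2$ and $c$ is any integer with $c\ge\|L\|+\|R\|$. Thus $w_\delta\le p^2\delta^4v/4\le\theta_\delta^2w_\delta$, and
\[
v=\inf_\delta\ \frac{4\theta_\delta^2\,w_\delta}{p^2\delta^4}.
\]
If $w$ were approximable from above, $v$ would be too. \hfill\IEEEQED

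\section{Proof of Lemma~\ref{lem:O}}\label{app:O}
Split $[1:m]$ into consecutive intervals of lengths $r_1,\dots,r_s$. Let $D_1=\diag(1,\dots,m)$. Let $D_2$ be skew-symmetric, with $(D_2)_{i,i+1}=1$ when $i$ and $i+1$ lie in the same interval, and no other nonzero entries above the diagonal. A matrix commutes with $D_1$ if and only if it is diagonal. It then commutes with $D_2$ if and only if it belongs to $\cD_1$.

With $J$ the $3\times3$ all-ones matrix, set
\[
T=\frac{(\Pi-\Pi^\T)\otimes D_1+(3I-J)\otimes D_2}{200\,(2m+6)},\qquad O=\bigl((\tfrac23J-I)\otimes I_m\bigr)(I-T)(I+T)^{-1}.
\]
The matrix $T$ is skew-symmetric, with $\|T\|\le1/200$. So $O$ is rational and orthogonal, and lies within $1/100$ of $(\frac23J-I)\otimes I_m$. It commutes with $\Pi\otimes I_m$, so its blocks have the form $O_{jl}=f_{l-j}$. The block $f_0$ is within $1/100$ of $-I/3$, and $f_1,f_2$ are within $1/100$ of $2I/3$. This proves parts 1 and 2. Since $O$ fixes every vector $(1,1,1)^\T\otimes x$, we also have $f_0+f_1+f_2=I$.

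For part 3, each $I_3\otimes\Xi$ with $\Xi\in\cD_1$ commutes with $T$, hence with $O$, and also with the $e_l$. Conversely, a matrix that commutes with all $e_l$ and $O^\T e_jO$ has the form $\diag(\Xi_1,\Xi_2,\Xi_3)$, and its conjugate by $O$ has the form $\diag(\Xi'_1,\Xi'_2,\Xi'_3)$. Thus
\[
f_{l-j}\,\Xi_l=\Xi'_j\,f_{l-j}\qquad\forall j,l.
\]
Taking $l=j$ and $l=j+1$ gives $\Xi_{j+1}=\varphi(\Xi_j)$, where $\varphi$ is conjugation by $f_1^{-1}f_0$. Both $f_0$ and $f_1$ are within $3\%$ of a multiple of $I$, so $\|\varphi-\mathrm{id}\|<1/2$ and $\varphi^2+\varphi+\mathrm{id}$ is invertible. From $(\varphi^3-\mathrm{id})\Xi_j=0$ we get $\varphi(\Xi_j)=\Xi_j$.

So all $\Xi_l$ equal one matrix $\Xi$, and all $\Xi'_j$ equal one matrix $\Xi'$. Summing $f_l\Xi=\Xi'f_l$ over $l$ gives $\Xi'=\Xi$. Hence $I_3\otimes\Xi$ commutes with $O$, and therefore with $T$. The matrices $\Pi-\Pi^\T$ and $3I-J$ are linearly independent, so $\Xi$ commutes with $D_1$ and $D_2$. \hfill\IEEEQED

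\section{Proof of Lemma~\ref{lem:snr}}\label{app:snr}
We may assume $\E S=0$. For $t\ge0$ let $Y_t=\sqrt tS+G$, $m_t=\E[S|Y_t]$ and $K_t=\Cov(S|Y_t)$. The Jacobian of $m_t$ as a function of $Y_t$ is $\sqrt tK_t$. We use the identities~\cite{GSV,PP}
\begin{equation}\label{eq:immse}
I(S;Y)=\frac12\int_0^\eps\bigl(\tr K-\E|m_t|^2\bigr)\,dt,\qquad\E|m_\eps|^2=\int_0^\eps\E\|K_t\|_F^2\,dt .
\end{equation}
The first two steps below are standard types of argument; compare~\cite{BG,AG,KO}.

\underline{\textit{Step 1: sub-Gaussianity.}}
Let $\psi(u)=\log\E e^{\langle u,S\rangle}$, and let $\alpha$ be the least constant such that $\psi(u)\le\alpha|u|^2/2$ for all $u$. It is finite because $S$ is bounded and centered. The Donsker--Varadhan inequality with linear test functions of $Y$ gives
\[
D(\pi'_Y\|\pi_Y)\ge\frac{\eps\,|\E_{\pi'}S|^2}{2(1+\eps\alpha)}.
\]
With~\eqref{eq:sdpi}, this yields $|\E_{\pi'}S|^2\le6(1+\eps\alpha)D(\pi'\|\pi)$. Since $\psi(u)=\max_{\pi'}[\langle u,\E_{\pi'}S\rangle-D(\pi'\|\pi)]$, it follows that $\alpha\le3(1+\eps\alpha)$. Hence $\alpha\le4$, $K\preceq4I$, and $|\E_{\pi'}S|^2\le8D(\pi'\|\pi)$. Taking for $\pi'$ the posterior law given $Y_t$, we obtain for every $t\ge 0$
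\begin{equation}\label{eq:mt}
\E|m_t|^2\le8I(S;Y_t)\le4t\tr K\le16t\nu .
\end{equation}

\underline{\textit{Step 2: maximal correlation.}}
Apply~\eqref{eq:sdpi} to $\pi'=(1+\xi g)\pi$ with $\E g=0$, and let $\xi\to0$. This gives $\Var\E[g(S)|Y]\le3\eps\Var g(S)$. An operator and its adjoint have the same norm, and $Y_t$ is a degraded version of $Y$ for $t\le\eps$. So for all square-integrable $h$,
\begin{equation}\label{eq:maxcor}
\Var\E[h(Y_t)|S]\le3\eps\Var h(Y_t),\qquad t\le\eps .
\end{equation}
We apply this entrywise to vectors and matrices.

\underline{\textit{Step 3: comparison with a higher SNR.}}
Let $\sigma=\sqrt\eps$, $t\le\eps$ and $\rho=\sqrt{t/\sigma}$. Couple the outputs by $Y_t=\rho Y_\sigma+\sqrt{1-\rho^2}\,G'$, with fresh noise $G'$. Then $\E|m_t|^2=\E\langle m_\sigma,m_t\rangle$, and the noises in $Y_\sigma$ and $Y_t$ have correlation $\rho$.

Given $S$, expand $m_\sigma$ and $m_t$ in orthonormal Hermite polynomials of their respective noises. Let $f_l(S)$ and $h_l(S)$ be the arrays of coefficients of degree $l$. Then
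\[
\E|m_t|^2=\sum_{l\ge0}\rho^l\,\E\langle f_l,h_l\rangle,\qquad\sum_l\E|f_l|^2\le16\sigma\nu,\qquad\sum_l\E|h_l|^2\le16t\nu ,
\]
where the last two bounds come from~\eqref{eq:mt}. We estimate the terms by Cauchy--Schwarz.
\begin{itemize}
\item For $l=0$, we have $h_0=\E[m_t|S]$ and $\E m_t=0$. By~\eqref{eq:maxcor}, the term is at most $(16\sigma\nu\cdot3\eps\cdot16t\nu)^{1/2}\le28\eps^{5/4}\nu$.
\item The terms with $l\ge2$ sum to at most $16\rho^2\sqrt{\sigma t}\,\nu\le16\eps^{5/4}\nu$.
\item For $l=1$, Gaussian integration by parts gives $f_1=\sqrt\sigma\,\E[K_\sigma|S]$ and $h_1=\sqrt t\,\E[K_t|S]$. Since $0\preceq\E K_\sigma,\E K_t\preceq K$,
\[
\rho\langle\E f_1,\E h_1\rangle=t\tr(\E K_\sigma\,\E K_t)\le t\tr K^2 .
\]
By~\eqref{eq:maxcor}, the rest of this term satisfies
\[
\rho\,\E\langle f_1,h_1-\E h_1\rangle\le\rho\,(16\sigma\nu)^{1/2}\bigl(3\eps t\,\E\|K_t\|_F^2\bigr)^{1/2}\le7\eps^{3/2}\bigl(\nu\,\E\|K_t\|_F^2\bigr)^{1/2}.
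\]
\end{itemize}
By~\eqref{eq:immse}, \eqref{eq:mt} and Cauchy--Schwarz, the last bound integrates over $t\in[0,\eps]$ to at most $28\eps^{5/2}\nu$. The first identity in~\eqref{eq:immse} now gives
\[
I(S;Y)\ge\frac\eps2\tr K-\frac{\eps^2}4\tr K^2-36\,\eps^{9/4}\nu .
\]
Finally, $K\preceq4I$ implies $\frac12\log\det(I+\eps K)\le\frac\eps2\tr K-\frac{\eps^2}{4}\tr K^2+11\eps^3\nu$. \hfill\IEEEQED

\section{Proof of the Converse in Theorem~\ref{thm:cap}}\label{app:conv}
In this appendix, $c$ denotes constants that may depend on the instance, but not on $n$, $\eps$ or $\eta$.

\subsection{Reduction to a covariance matrix}
Fix $n$ and a finitely supported $(U,X^n)$ with $\E|X^n|^2\le nP$. For a law $\pi$ on the support of $X^n$, let
\[
\Phi(\pi)=\sum_kI_\pi(X^n;Z_k^n)-\mu\sum_jI_\pi(X^n;Y_j^n).
\]
Bound each minimum in~\eqref{eq:multi} by an average, and write $I(U;Y_j^n)=I(X^n;Y_j^n)-I(X^n;Y_j^n|U)$. Three times the bracket in~\eqref{eq:multi} is then at most
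\begin{equation}\label{eq:split}
\mu\sum_jI(X^n;Y_j^n)+\max_\pi\Phi(\pi).
\end{equation}

Let $K'$ be the covariance of $X^n$. The matrices $I+\eps a_j(K'-Q)a_j$, restricted to the ranges of the $a_j$, are positive definite. They have total dimension $nd$ and total trace at most $nd(1+\eps)$. The Gaussian entropy bound, \eqref{eq:logdet} and the concavity of the logarithm give
\begin{equation}\label{eq:first}
\sum_jI(X^n;Y_j^n)\le3nb_Y+\frac{nd}{2}\log(1+\eps).
\end{equation}

Now let $\pi$ maximize $\Phi$, and let $K$ be its covariance. For any channel with output $Y$ and any $\pi'\ll\pi$,
\[
I_{\pi'}(X;Y)=\sum_x\pi'(x)D(P_{Y|x}\|\pi_Y)-D(\pi'_Y\|\pi_Y).
\]
Hence, for a function $\phi$ that depends only on $\pi$,
\[
\Phi(\pi')=\E_{\pi'}\phi-\sum_kD(\pi'_{Z_k}\|\pi_{Z_k})+\mu\sum_jD(\pi'_{Y_j}\|\pi_{Y_j}).
\]
The divergences are of second order in $\pi'-\pi$. So optimality forces $\phi=\Phi(\pi)$ on the support of $\pi$. Then $\Phi(\pi')\le\Phi(\pi)$ and data processing give
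\[
\mu\sum_jD(\pi'_{Y_j}\|\pi_{Y_j})\le\sum_kD(\pi'_{Z_k}\|\pi_{Z_k})\le3D(\pi'\|\pi).
\]

Since $\mu\ge1/\eps$, the vector $S_j=\eps^{-1/2}A_j^{1/2}X^n$ satisfies~\eqref{eq:sdpi}. Indeed, any law of $S_j$ lifts to a law of $X^n$ with the same divergence, by keeping the conditional law of $X^n$ given $S_j$. Lemma~\ref{lem:snr} now has two consequences. First,
\[
K^{1/2}a_jK^{1/2}\preceq\eps^{-1}K^{1/2}A_jK^{1/2}\preceq4I,
\]
and summing over $j$ gives $K\preceq12I$. Second,
\[
I_\pi(X^n;Y_j^n)\ge\tfrac12\log\det(I+A_jK)-50\eps^{9/4}nd .
\]
Use the Gaussian entropy bound for the $Z_k$, and combine with~\eqref{eq:logdet}, \eqref{eq:split} and~\eqref{eq:first}. We obtain
\begin{equation}\label{eq:red}
C(\mu)\le C_0+\sup_n\ \sup_{-Q\preceq\Delta\preceq12I}\frac{F(\Delta)}{6n}+c\,\eps^{5/4}.
\end{equation}

\subsection{Expansion of $F$}
Let $-Q\preceq\Delta\preceq12I$, and put $\lambda(x)=x-\log(1+x)$. Since $\sum_k\Gamma_k=\mu\sum_j\Lambda_j$, the linear terms cancel and
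\[
F(\Delta)=\mu\sum_j\tr\lambda(\eps a_j\Delta a_j)-\sum_k\tr\lambda\bigl(\Gamma_k^{1/2}\Delta\Gamma_k^{1/2}\bigr).
\]
By Taylor's formula, the first sum is at most $\frac\eps2\sum_j\|a_j\Delta a_j\|_F^2+c\eps^2n$.

For the second sum, list first the blocks $k$ and $(k+1)'$, on which $\Gamma_k=1$, and write
\[
\Gamma_k^{1/2}\Delta\Gamma_k^{1/2}=\begin{pmatrix}H_k&\sqrt\eps\,V_k\\ \sqrt\eps\,V_k^\T&\eps H_k'\end{pmatrix}\succeq-\tfrac12I .
\]
Here $\|V_k\|\le c$ and the spectrum of $H_k$ lies in $[-\frac12,12]$, where $\lambda(x)\ge x^2/26$. Apply the Schur determinant formula, bound the logarithm of the determinant of the Schur complement by $\log\det(I+X)\le\tr X$, and use $(I+H_k)^{-1}\succeq I-H_k$. This gives
\begin{align*}
\tr\lambda\bigl(\Gamma_k^{1/2}\Delta\Gamma_k^{1/2}\bigr)&\ge\tr\lambda(H_k)+\eps\tr\bigl(V_k^\T(I+H_k)^{-1}V_k\bigr)\\
&\ge\tfrac1{26}\|H_k\|_F^2+\eps\|V_k\|_F^2-c\eps\sqrt n\,\|H_k\|_F\\
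&\ge\eps\bigl(2\|H_k\|_F^2+\|V_k\|_F^2\bigr)-c\eps^2n ,
\end{align*}
where the last line uses $2\eps\le1/50<1/26$.

Write $\Delta=\Delta^{\rm m}+\Delta^{\rm r}$, where $\Delta^{\rm m}$ keeps only the block entries $(l,l')$ and $(l',l)$, $l\in[1:3]$. In $\sum_k(2\|H_k\|_F^2+\|V_k\|_F^2)$, the squared norms of the block entries of $\Delta$ have the following weights:
\begin{itemize}
\item the entries of $\Delta^{\rm m}$ have weight $\beta$;
\item the entries $(l,l+1)$ and $((l+1)',l')$ have weight $\beta$, and their transposes have weight $10$;
\item all other entries have weight $2$ or $10$.
\end{itemize}
As $\Delta$ is symmetric, the total is at least $\beta\|\Delta^{\rm m}\|_F^2+2\|\Delta^{\rm r}\|_F^2$. Define
\[
q(\Delta)\equiv\|\Delta^{\rm r}\|_F^2+\sum_{i\ne j}\|a_i\Delta a_j\|_F^2 .
\]
Using $\sum_{i,j}\|a_i\Delta a_j\|_F^2=\|\Delta\|_F^2$ and $\frac12-\beta=\frac\eta2$, we arrive at
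\begin{equation}\label{eq:Fq}
F(\Delta)\le\frac{\eps\eta}{2}\|\Delta\|_F^2-\frac\eps2\,q(\Delta)+c\eps^2n .
\end{equation}

\subsection{Rounding to a feasible matrix}
Consider $q$ as a quadratic form on all of $\R^{d\times d}$. By Lemma~\ref{lem:O}, its kernel $\mathcal L$ consists of the matrices with zero diagonal halves whose two off-diagonal halves belong to $I_3\otimes\cD_1$. Let $c_0$ be its smallest positive eigenvalue. On $\R^{d\times d}\otimes\R^{n\times n}$ the form acts on the first factor only.

Let $\Delta_0$ be the orthogonal projection of $\Delta$ onto $\mathcal L\otimes\R^{n\times n}$, and put $e=\|\Delta-\Delta_0\|_F^2/n$. Then
\[
q(\Delta)\ge c_0\,en .
\]
The projection commutes with transposition, so $\Delta_0$ has the form~\eqref{eq:Delta} with $\Xi\in\cD_n$. Each $n\times n$ entry of $\Delta_0$ is a fixed linear combination of those of $\Delta$, so $\|\Delta_0\|\le c$.

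We claim that
\begin{equation}\label{eq:round}
\|\Delta\|_F^2/n\le6w+c\,e^{1/4}.
\end{equation}
If $e\ge d^{-2}$, this follows from $\|\Delta\|\le12$. Otherwise, note that at most $\sqrt e\,n$ eigenvalues of $\Delta-\Delta_0$ exceed $e^{1/4}$ in modulus. Split each corresponding eigenvector into $d$ vectors of $\R^n$, and let $\mathcal V$ be the orthogonal complement of all these vectors. Its dimension $n'$ is at least $(1-d\sqrt e)n>0$. The compression of $\Delta-\Delta_0$ to $\R^d\otimes\mathcal V$ has norm at most $e^{1/4}$.

The compression $\Delta_1$ of $\Delta_0$ to $\R^d\otimes\mathcal V$ has the form $\Delta(\Xi')$ with $\Xi'\in\cD_{n'}$, and
\[
Q+\Delta_1\succeq-e^{1/4}I\succeq-c\,e^{1/4}Q .
\]
So $\Xi'/(1+ce^{1/4})$ is feasible in~\eqref{eq:w}, and $\|\Delta_1\|_F^2\le6wn(1+ce^{1/4})^2$. The compression removes at most $2d(n-n')\|\Delta_0\|^2\le c\sqrt e\,n$ from the squared Frobenius norm. Since $\|\Delta\|_F^2=\|\Delta_0\|_F^2+en$, this proves~\eqref{eq:round}.

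Combining~\eqref{eq:red}, \eqref{eq:Fq} and~\eqref{eq:round},
\[
\frac{2\,(C(\mu)-C_0)}{\eps\eta}\le w+\sup_{e\ge0}\Bigl(c\,e^{1/4}-\frac{c_0e}{6\eta}\Bigr)+\frac{c\,\eps^{1/4}}{\eta}.
\]
The supremum is $O(\eta^{1/3})$. Letting $\eps\to0$ and then $\eta\to0$ proves~\eqref{eq:upper}. \hfill\IEEEQED

\section{Converse for Two Primary Receivers}\label{app:two}
Fix a code, and write $W=W_1$ and $X_i=(X_{1,i},X_{2,i})$. Only the marginal channels matter, so we may couple the outputs at each time as convenient. Let $U_i=(W,Y_1^{i-1},Y_{2,i+1}^n)$. For an output $V$, define
\[
\TC(V)=\sum_iH(V_i|W)-H(V^n|W),\qquad J(V)=\sum_iI(U_i;V_i|W).
\]
Letterwise data processing gives $\TC(Y_j)\le\TC(Z_k)$ for all $j,k$. The chain rule and the Csisz\'ar--K\"orner sum identity~\cite{CK} give
\[
J(Y_j)=\TC(Y_j)+\Omega,\quad j=1,2,\qquad\Omega\equiv\sum_iI(Y_{2,i+1}^n;Y_{1,i}|W,Y_1^{i-1})\ge0 .
\]

Fix $k$ and let $U'_i=(W,Y_1^{i-1},Z_{k,i+1}^n)$. For each $i$, the outputs can be coupled so that $U_i-U'_i-X_i-Z_{k,i}-Y_{1,i}$ is a Markov chain. Thus $I(U'_i;Y_{1,i}|U_i)\le I(U'_i;Z_{k,i}|U_i)$. Summing over $i$ and using the sum identity again,
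\[
J(Z_k)-J(Y_1)\le\sum_i\bigl[I(U'_i;Z_{k,i}|W)-I(U'_i;Y_{1,i}|W)\bigr]=\TC(Z_k)-\TC(Y_1).
\]
Hence $J(Z_k)\le\TC(Z_k)+\Omega$.

Let $\tau=\max_j\TC(Y_j)$ and $\theta=\tau/(\tau+\Omega)$, with $\theta=0$ if $\tau=0$. Since $\TC(Y_j)\le\tau\le\TC(Z_k)$,
\[
\theta J(Y_j)\ge\TC(Y_j),\qquad\theta J(Z_k)\le\TC(Z_k).
\]
Take a uniform time index $T$ and an independent Bernoulli$(\theta)$ variable $B$. Let $U=(T,B,U_T)$ if $B=1$, and $U=(T,B,W)$ otherwise. For the letters at time $T$, and since $U$ determines $X_1$,
\begin{align*}
nI(UX_1;Y_j)&\ge\sum_iI(W;Y_{j,i})+\theta J(Y_j)\ge I(W;Y_j^n),\\
nI(X_2;Z_k|UX_1)&=\sum_iI(X_i;Z_{k,i}|W)-\theta J(Z_k)\ge I(X^n;Z_k^n|W).
\end{align*}
Fano's inequality now yields~\eqref{eq:sup}. \hfill\IEEEQED

\section{The Example with Three Primary and Two Secondary Receivers}\label{app:ex}
Logarithms in this appendix are in base $5$.

\underline{\textit{Achievability:}}
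Take two independent uniform input letters $(S,V_0,V)$ and $(S',V_0',V')$. Let $U=(S,S')$ if $S=S'$, and $U=(S,S',V'-V)$ otherwise. When $S\ne S'$:
\begin{itemize}
\item $Y_j$ learns one symbol about $V'-V$ if neither letter is erased, which has probability $1/16$;
\item given $U$, $Z_1$ sees two redundant symbols if it sees both $V$ and $V'$, which has probability $1/16$;
\item given $U$, $Z_2$ sees one redundant symbol if $J=J'\le3$, which has probability $3/16$. In all other cases it sees two linearly independent forms.
\end{itemize}
Since $S\ne S'$ has probability $1/2$, over the two letters
\begin{gather*}
I(U;Y_j^2)=2\log2+\tfrac1{32},\\
I(X^2;Z_1^2|U)=1+\tfrac{31}{32}-\tfrac1{16}=\tfrac{61}{32},\qquad I(X^2;Z_2^2|U)=2-\tfrac3{32}=\tfrac{61}{32}.
\end{gather*}
Lemma~\ref{lem:inner}, applied to pairs of letters, shows that $(\log2+\frac1{64},\frac{61}{64})$ is achievable.

\underline{\textit{The pair is not in $\cR$:}}
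For a single-letter law, let $h=H(S|U)$, $\delta_j=1-H(\ell_j|U,S)\ge0$ and $\delta=2-H(V|U,S)$. Then
\begin{gather*}
I(U;Y_j)\le\log2-h+\tfrac14\delta_j,\\
I(X;Z_1|U)\le h+\tfrac{63}{64}-\tfrac14\delta,\qquad I(X;Z_2|U)=h+1-\tfrac14\sum_{j=1}^4\delta_j .
\end{gather*}
If the pair satisfied~\eqref{eq:sup}, we would have
\[
\delta_j\ge\tfrac1{16}+4h\quad(j\le3),\qquad\sum_{j=1}^4\delta_j\le\tfrac3{16}+4h,\qquad\delta\le\tfrac18+4h .
\]
This forces $h=\delta_4=0$, $\delta_1=\delta_2=\delta_3=\frac1{16}$ and $\delta\le\frac18$. For distinct $i,j\le3$ we have $\delta=\delta_i+\delta_j+I(\ell_i;\ell_j|U,S)$. So $v_1$, $v_2$ and $v_1+v_2$ are pairwise independent given each value of $(U,S)$.

Fix such a value. If $v_2$ takes two values, the law of $v_1$ is invariant under a nonzero shift of $\mathbb F_5$, and so is uniform. The same holds with $v_1$ and $v_2$ exchanged. Hence $V$ is either constant or uniform. Since $\delta_4=0$, it is always uniform. Then $\delta_1=0$, a contradiction. \hfill\IEEEQED

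\section{Proof of Theorem~\ref{thm:dm}}\label{app:dm}
It suffices to take $N=M=3$. Let $C_G(\mu)$ be the supremum in~\eqref{eq:multi} for the channel~\eqref{eq:channel}, restricted to the Gaussian inputs used to prove~\eqref{eq:lower}. We compute an integer $b$ and a finite rational channel satisfying Assumption~\ref{ass}, whose weighted sum capacity $C'(\mu)$ obeys
\begin{equation}\label{eq:sandwich}
C_G(\mu)-\eps^2\le C'(\mu)/b\le C(\mu)+\eps^2 .
\end{equation}
Then Theorem~\ref{thm:cap} and~\eqref{eq:inf} hold with $C'(\mu)/b+\eps^2$ in place of $C(\mu)$. The theorem follows from Lemma~\ref{lem:hard} and parallel copies, as in the proof of Theorem~\ref{thm:main}.

\underline{\textit{Input quantization:}}
In those Gaussian inputs every letter has law $\mathcal N(0,Q+I)$, whatever $n$ and $\Xi$ are. Take $b$ independent copies of $(U,X^n)$, and group their $i$-th letters into $\bar X_i\in\R^{bd}$. Fix a small rational $\xi>0$. By the law of large numbers, for large $b$ there is a quantizer $\varphi$ with
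\[
\E|\varphi(\bar X_i)-\bar X_i|^2<\xi^2b ,
\]
whose values form a finite set $\mathcal X$ of rational points in the ball of radius $\sqrt{bP}$. We can find $b$ and $\varphi$ by search among quantizers with rational boxes as cells. Every code over $\mathcal X$ satisfies the power constraint.

For random vectors $S,S'\in\R^\nu$ on a common probability space,
\begin{equation}\label{eq:cont}
\bigl|I(S;S+G)-I(S';S'+G)\bigr|\le\frac\nu2\log\frac1{1-\xi}+\frac{\E|S-S'|^2}{2\xi}.
\end{equation}
To see this, split $G=G_1+G_2$ into independent parts of variances $1-\xi$ and $\xi$. Then $I(S;S+G)\le I(S';S'+G_1)+I(S-S';S-S'+G_2)$. Use $h(S'+G_1)\le h(S'+G)$ for the first term and the power bound for the second, and then exchange $S$ and $S'$.

Apply~\eqref{eq:cont} with and without conditioning on the auxiliary variable, recalling that $A_j,B_k\preceq2I$. Quantization changes each information term in~\eqref{eq:multi} by $O(d\xi)$ per Gaussian channel use, with an absolute constant. So for a computable choice of $\xi$, the channel with input alphabet $\mathcal X$ satisfies~\eqref{eq:sandwich} with $\eps^2/2$ in place of $\eps^2$.

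\underline{\textit{Output quantization:}}
For two channels with input alphabet $\mathcal X$, let
\[
\rho(Y,Y')=\max_\pi|I_\pi(X;Y)-I_\pi(X;Y')| .
\]
Replacing one letter at a time shows that $I(X^n;Y^n|U)$ and $I(X^n;Y'^n|U)$ differ by at most $n\rho$. Thus $I(U;Y^n)$ and $I(U;Y'^n)$ differ by at most $2n\rho$. The quantity $\rho$ is computable for the channels at hand, and degradedness of finite rational channels is decided by a linear program. Exhaustive search will therefore complete the construction, provided that finite rational pairwise degraded channels exist for which all six distances are arbitrarily small.

To see that they exist, quantize each $Y_j$ by a finite partition into boxes. Quantize each $Z_k$ likewise, and append to it quantized copies of $Y_1,Y_2,Y_3$ simulated from the unquantized $Z_k$. This preserves pairwise degradedness. By Dini's theorem, the distances tend to zero along refining partitions that generate the Borel sets.

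Next, round all transition probabilities to rationals, and let each secondary receiver observe the input itself, instead of its usual output, with a small rational probability $\xi'$. All cell probabilities of the $Y_j$ are positive. So if the rounding is fine enough, the rounded law of $Y_j$ dominates $1-\xi'$ times the law of its copy in $Z_k$, for every input. The remainder can be simulated when the input is observed. Hence Assumption~\ref{ass} holds, and the distances remain small by continuity. \hfill\IEEEQED

\begin{thebibliography}{99}
\bibitem{Devroye} N.~Devroye, P.~Mitran, and V.~Tarokh, ``Achievable rates in cognitive radio channels,'' \emph{IEEE Trans. Inf. Theory}, vol.~52, no.~5, 2006.
\bibitem{Wu} W.~Wu, S.~Vishwanath, and A.~Arapostathis, ``Capacity of a class of cognitive radio channels: Interference channels with degraded message sets,'' \emph{IEEE Trans. Inf. Theory}, vol.~53, no.~11, 2007.
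\bibitem{Jovicic} A.~Jovi\v{c}i\'c and P.~Viswanath, ``Cognitive radio: An information-theoretic perspective,'' \emph{IEEE Trans. Inf. Theory}, vol.~55, no.~9, 2009.
\bibitem{BPS} M.~Benammar, P.~Piantanida, and S.~Shamai, ``Capacity results for the multicast cognitive interference channel,'' arXiv:1603.01420, 2016.
\bibitem{WLSSV} H.~Weingarten, T.~Liu, S.~Shamai, Y.~Steinberg, and P.~Viswanath, ``The capacity region of the degraded multiple-input multiple-output compound broadcast channel,'' \emph{IEEE Trans. Inf. Theory}, vol.~55, no.~11, pp.~5011--5023, 2009.
\bibitem{ChongLiang} H.-F.~Chong and Y.-C.~Liang, ``The capacity region of a class of two-user degraded compound broadcast channels,'' in \emph{Proc. IEEE Int. Symp. Inf. Theory}, 2013.
\bibitem{HLL} M.~Huang, Y.~Liu, and Y.~Liu, ``Sub-optimality of Marton's inner bound for the two-receiver broadcast channel,'' arXiv:2608.19869, 2026.
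\bibitem{Wydaeghe} R.~Wydaeghe, ``The uncomputability of Gaussian network capacity,'' arXiv:2612.51166.
\bibitem{MIP} Z.~Ji, A.~Natarajan, T.~Vidick, J.~Wright, and H.~Yuen, ``$\mathsf{MIP}^*=\mathsf{RE}$,'' arXiv:2001.04383, 2020.
\bibitem{GSV} D.~Guo, S.~Shamai, and S.~Verd\'u, ``Mutual information and minimum mean-square error in Gaussian channels,'' \emph{IEEE Trans. Inf. Theory}, vol.~51, no.~4, 2005.
\bibitem{PP} M.~Payar\'o and D.~P.~Palomar, ``Hessian and concavity of mutual information, differential entropy, and entropy power in linear vector Gaussian channels,'' \emph{IEEE Trans. Inf. Theory}, vol.~55, no.~8, 2009.
\bibitem{BG} S.~G.~Bobkov and F.~G\"otze, ``Exponential integrability and transportation cost related to logarithmic Sobolev inequalities,'' \emph{J. Funct. Anal.}, vol.~163, 1999.
\bibitem{AG} R.~Ahlswede and P.~G\'acs, ``Spreading of sets in product spaces and hypercontraction of the Markov operator,'' \emph{Ann. Probab.}, vol.~4, no.~6, 1976.
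\bibitem{KO} B.~Klartag and O.~Ordentlich, ``The strong data processing inequality under the heat flow,'' arXiv:2406.03427, 2024.
\bibitem{CK} I.~Csisz\'ar and J.~K\"orner, ``Broadcast channels with confidential messages,'' \emph{IEEE Trans. Inf. Theory}, vol.~24, no.~3, 1978.
\end{thebibliography}
\end{document}
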